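\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Mu}{\widetilde M}
\newcommand{\intd}{\,\mathrm d}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The variation of the discrete uncentred maximal function]
{The discrete uncentred maximal operator is bounded on BV in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B25; Secondary 26B30, 39A12}
\keywords{Discrete maximal function, bounded variation, fractional maximal function}

\begin{abstract}
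We prove the endpoint variation bound for the discrete uncentred Hardy--Littlewood maximal operator on $\Z^d$, for every dimension and every convex body. The bound extends to all translation invariant families of averages of bounded eccentricity. We also settle the endpoint question of Carneiro and Madrid for uncentred fractional maximal operators of every order and for centred ones of positive order.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$ and let $\Omega\subset\R^d$ be a compact convex set with the origin in its interior. For $c\in\R^d$ and $r\geq0$ put $\Omega_{c,r}=(c+r\Omega)\cap\Z^d$. This paper studies the discrete uncentred Hardy--Littlewood maximal function of $f\colon\Z^d\to\R$,
\[
\Mu f(x)=\sup_{\Omega_{c,r}\ni x}\frac1{\#\Omega_{c,r}}\sum_{y\in\Omega_{c,r}}|f(y)|.
\]
With $\partial_if(x)=f(x+e_i)-f(x)$, the variation of $f$ is
\[
\var(f)=\sum_{i=1}^d\sum_{x\in\Z^d}|\partial_if(x)|.
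\]
A function of finite variation is bounded, so its maximal function is finite.

For $d=1$, Bober, Carneiro, Hughes and Pierce \cite{BCHP12} showed that
\begin{equation}\label{e:main}
\var(\Mu f)\leq C\var(f)
\end{equation}
with $C=1$. Whether \eqref{e:main} holds for $d\geq2$ is the basic case of a question of Carneiro and Madrid \cite[Question~D]{CM17}, see also \cite[Section~6]{Car19}. Our main result is that it does.

\begin{theorem}\label{t:main}
There is a constant $C=C(d,\Omega)$ such that \eqref{e:main} holds for every $f\colon\Z^d\to\R$ of finite variation.
\end{theorem}

The proof uses neither dilations nor precise lattice point counts, and it gives a more general statement. Let $|x|=\max_i|x_i|$ and $Q(c,r)=\{y\in\R^d\mid|y-c|\leq r\}$. All distances refer to this norm. Given an integer $\kappa\geq1$, a \emph{$\kappa$-average} is a pair $(A,\mu)$ of a set $A\subset\Z^d$ and a probability measure $\mu$ on $\Z^d$ such that, for some $c\in\R^d$, $r>0$ and convex $K\subset\R^d$,
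\begin{equation}\label{e:average}
\begin{gathered}
A=K\cap\Z^d,\qquad Q(c,r)\subseteq K\subseteq Q(c,\kappa r),\\
\supp\mu\subseteq Q(c,\kappa r),\qquad \max_z\mu(z)\leq\kappa r^{-d}.
\end{gathered}
\end{equation}
We write $\mu(f)=\sum_z\mu(z)f(z)$. A family $\F$ of $\kappa$-averages defines the maximal function
\[
M_\F f(x)=\sup\bigl(\{|f(x)|\}\cup\{\mu(|f|)\mid(A,\mu)\in\F,\ x\in A\}\bigr).
\]
We call $\F$ \emph{translation invariant} if $(A+h,\mu(\cdot-h))\in\F$ whenever $(A,\mu)\in\F$ and $h\in\Z^d$.

\begin{theorem}\label{t:general}
Let $\F$ be a translation invariant family of $\kappa$-averages. Then
\[
\var(M_\F f)\leq C(d,\kappa)\var(f)
\]
for every $f\colon\Z^d\to\R$ of finite variation.
\end{theorem}

Theorem~\ref{t:main} is a special case. Indeed, if $Q(0,a)\subseteq\Omega\subseteq Q(0,\kappa a)$ and $r>0$, then a nonempty set $\Omega_{c,r}$ has at least $\max(1,\lfloor2ar\rfloor^d)\geq(ar)^d$ points, so together with its uniform measure it is a $\kappa$-average. Theorem~\ref{t:general} also allows integer centres, an arbitrary set of radii, shapes that change with the scale, and nontangential operators of any positive aperture.

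The best previous bound for general $d$ and $\Omega$ that we know of is $\var(\Mu f)\leq C\|f\|_{\ell^1}$, due to Carneiro and Hughes \cite{CH12}. Madrid \cite{Mad17} found its sharp constant for cubes. For the indicator function of a cube of side $n$, this bound is of order $n^d$, whereas \eqref{e:main} gives the correct order $n^{d-1}$. In one dimension, Temur \cite{Tem13} proved the centred version of \eqref{e:main} by the method of Kurka \cite{Kur15}, and Bilz and Weigt \cite{BW21} obtained the constant $1$ for indicator functions.

The corresponding problem on $\R^d$ was posed by Haj\l asz and Onninen \cite{HO04}. Weigt solved it for uncentred balls and indicator functions \cite{Wei22a}, and for uncentred cubes and general functions \cite{Wei21}. Recent preprints treat centred discs \cite{Ope26} and centred $C^{1,\theta}$ convex bodies \cite{Lon26}. For $d\geq2$ we know of no way to transfer such bounds to the lattice, since the sets $\Omega_{c,r}$ are not dilates of one another and their cardinalities jump irregularly.

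\subsection{Fractional setting}

For $0\leq\beta<d$, the uncentred fractional maximal function is
\[
\Mu_\beta f(x)=\sup_{\Omega_{c,r}\ni x}(\#\Omega_{c,r})^{\beta/d-1}\sum_{y\in\Omega_{c,r}}|f(y)|.
\]
The centred one, $M_\beta f(x)$, is obtained by requiring $c=x$. Write $\|\nabla g\|_q^q=\sum_i\|\partial_ig\|_{\ell^q}^q$. Carneiro and Madrid \cite[Theorem~3]{CM17} considered, for $M\in\{\Mu_\beta,M_\beta\}$ and $0\leq\alpha\leq1$, the inequality
\begin{equation}\label{e:frac}
\|\nabla Mf\|_q\leq C\var(f)^{1-\alpha}\|f\|_{\ell^1}^\alpha,\qquad f\in\ell^1(\Z^d).
\end{equation}
They proved it for $q\geq1$ with $q>d/(d-\beta+\alpha)$, and at the endpoint $q=d/(d-\beta+\alpha)$ when $\beta\geq1$ and $\alpha<1$. Their Question~D asks whether the endpoint inequality holds for all $\alpha\leq\beta$.

\begin{theorem}\label{t:frac}
Let $0\leq\beta<d$, $0\leq\alpha\leq\min(\beta,1)$ and $q=d/(d-\beta+\alpha)$. Then $\Mu_\beta$ satisfies \eqref{e:frac} with some $C=C(d,\Omega,\alpha,\beta)$ if and only if $\alpha<1$. If $\beta>0$, the same is true for $M_\beta$.
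\end{theorem}

The only case of the question that we do not treat is the centred operator with $\alpha=\beta=0$. For $0<\beta<1$ and $\alpha=0$, the inequality was known for the one-dimensional uncentred operator \cite{CM17}, and its analogue on $\R^d$ is a theorem of Weigt \cite{Wei22b}.

\subsection{Proof strategy}

Our argument has a parallel in the local variation bound of Bilz and Weigt \cite{BW21}, which Carneiro and Weigt \cite{CW26} extended to other kernels. On an interval where $f$ vanishes, their proof distinguishes two kinds of averages. Those that see mass on one side only increase when they are moved towards that mass. The others have large radius and therefore obey a gradient bound. As a result, the oscillation of the maximal function is paid for by the variation of $f$ that lies \emph{below} the graph of the maximal function.

Similar mechanisms appear here at every location and scale. The counterpart of the gradient bound is a perimeter bound for unions of large convex sets. In order to move averages, we need a direction in which $f$ increases. The next result provides one, up to errors that are summable over all scales. A \emph{dyadic cube} is a set $P=\ell(a+[0,1)^d)$ with $a\in\Z^d$ and side $\ell=\ell(P)\in\{1,2,4,\ldots\}$. For $\sigma\in\{-1,1\}^d$ define the cone
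\[
\Gamma_\sigma=\{h\in\Z^d\mid\sigma_ih_i\geq|h|/2\text{ for all }i\}.
\]
We write $s_\pm=\max(\pm s,0)$.

\begin{proposition}\label{p:mono}
Let $L\geq1$ and let $f\colon\Z^d\to\R$ have finite variation. To each dyadic cube $P$ one can assign $\sigma(P)\in\{-1,1\}^d$ and $b(P)\geq0$ such that the following holds:
\begin{enumerate}
\item For all $h\in\Gamma_{\sigma(P)}$ with $|h|\leq L\ell(P)$,
\begin{equation}\label{e:mono}
\sum_{x\in\Z^d;\,\dist(x,P)\leq L\ell(P)}(f(x)-f(x+h))_+\leq\ell(P)b(P).
\end{equation}
\item $\sum_Pb(P)\leq C(d,L)\var(f)$.
\end{enumerate}
\end{proposition}

\begin{example}
Let $d=1$ and let $f$ be the indicator function of the nonnegative integers. We can take $\sigma(P)=1$ and $b(P)=0$ throughout. With the opposite sign, or with absolute values in \eqref{e:mono}, each of the cubes $[0,2^j)$ would need $b(P)\geq1$.
\end{example}

Proposition~\ref{p:mono} is proved in Section~\ref{s:mono}. The reason behind it is that smoothing $f$ loses variation wherever a partial difference takes both signs, and the total loss is at most $\var(f)$. Telescoping $L^1$ norms in this way is familiar from the martingale arguments in \cite{ASW21}. A summable measure of nonmonotonicity also appears in the work of Cheeger, Kleiner and Naor \cite{CKN11}.

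In Section~\ref{s:general} we estimate the boundary of $\{M_\F f>t\}$. If a nearby cube deep inside this set is half filled by $\{f>t\}$, then the relative isoperimetric inequality supplies enough variation of $f$ to pay for the boundary. This step follows the level set method of \cite{Wei22a,Wei21}. The difficult sets $A$ are those in which $\{f>t\}$ has low density. We slide such a set in the direction $\sigma(P)$. Its average hardly decreases, and eventually it reaches a region where $\{f>t\}$ has high density. On the way it passes over a half filled cube. This works for all $t$ outside an interval whose length is controlled by $b(P)$.

Section~\ref{s:frac} treats $\beta>0$. It uses the gradient bound of \cite{BW21} and does not depend on Proposition~\ref{p:mono}.

\subsection{Further remarks}

\subsubsection*{The hypotheses of Theorem~\ref{t:general}}

Some bound on the eccentricity is needed. For the family of all axis-parallel rectangles in $\Z^2$, the maximal function of a unit point mass at the origin is $(1+|x_1|)^{-1}(1+|x_2|)^{-1}$, which has infinite variation. Translation invariance cannot be dropped either. On $\Z$, pair $[4^k,2\cdot4^k]\cap\Z$ with the uniform measure on $[-4^k,0]\cap\Z$ for each $k\geq1$. These are $5$-averages, and the maximal function of the indicator function of $(-\infty,0]$ has infinitely many jumps of size $1$.

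\subsubsection*{Nontangential maximal functions on $\R^d$}

Let $\varphi$ be a bounded, compactly supported probability density on $\R^d$, let $S\subseteq(0,\infty)$ be nonempty and put
\[
\mathcal Nf(x)=\max\Bigl(|f(x)|,\ \sup_{r\in S;\,x\in c+r\Omega}\int_{\R^d}|f(c+ry)|\varphi(y)\intd y\Bigr).
\]
Theorem~\ref{t:general} implies that $|\mathrm D\mathcal Nf|(\R^d)\leq C(d,\Omega,\varphi)|\mathrm Df|(\R^d)$ for $f\in\mathrm{BV}(\R^d)$.

To see this, first let $S$ be finite and $0\leq f\in C_{\mathrm c}^1(\R^d)$. For $n\geq1/\min S$, pair each $\Omega_{nc,nr}$ with the law of the lattice point nearest to $n(c+rY)$, where $Y$ has density $\varphi$. This is a translation invariant family of $\kappa$-averages with $\kappa=\kappa(d,\Omega,\varphi)$. The corresponding maximal function of $f(\cdot/n)$ is $\mathcal Nf(\cdot/n)+O(1/n)$, and $\mathcal Nf$ is Lipschitz continuous. We pass to step functions on the grid of mesh $1/n$ and let $n\to\infty$. The bound then follows from the lower semicontinuity of the variation. It extends to $f\in\mathrm{BV}(\R^d)$ by strict approximation of $|f|$, because for finite $S$ the averages converge uniformly. Finally, we exhaust a countable dense subset of a general $S$ by finite sets. The maximal functions increase to $\mathcal Nf$, which is locally integrable because $f\in L^{d/(d-1)}(\R^d)$. Lower semicontinuity applies once more.

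\subsubsection*{Notation}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $d$ and on those of the parameters $L,\kappa,\Omega,\alpha,\beta$ that are in use. We write $X\approx Y$ if $X\lesssim Y\lesssim X$.

\section{Proof of Proposition~\ref{p:mono}}\label{s:mono}

Fix a function $f$ of finite variation. Let $Z_k=Q(0,2^k)\cap\Z^d$ and smooth $f$ repeatedly by setting
\[
f_0=f,\qquad f_{k+1}(x)=\frac1{\#Z_k}\sum_{z\in Z_k}f_k(x+z).
\]
By the triangle inequality, $\var(f_k)$ is nonincreasing in $k$. For $0\leq k\leq J$, $y\in\Z^d$ and $\sigma\in\{-1,1\}^d$ let
\[
N^\sigma_{k,J}(y)=\sum_{i=1}^d\sum_{x\in y+Z_J}(\sigma_i\partial_if_k(x))_-,
\qquad
D_J(y)=\min_\sigma\sum_{k=0}^J2^{k-J}N^\sigma_{k,J}(y).
\]
The first lemma compares these quantities with the variation lost by smoothing.

\begin{lemma}\label{l:loss}
We have $\sum_{J\geq0}\sum_{y\in\Z^d}2^{-Jd}D_J(y)\leq2\cdot6^d\var(f)$.
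\end{lemma}

\begin{proof}
Let $Y_0,Y_1,\ldots$ be independent, with $Y_k$ uniform on $Z_k$. For $k\leq J$ let $W_{k,J}$ be the law of $Y_k+\dots+Y_J$, so that $f_{J+1}=W_{k,J}*f_k$. The coordinates of $Y'=Y_k+\dots+Y_{J-1}$ are independent, symmetric and at most $2^J$ in absolute value. Let $z\in Z_J$. With probability at least $2^{-d}$ we have $z_iY'_i\geq0$ for all $i$, and in that event $z-Y'\in Z_J$. Hence
\begin{equation}\label{e:W}
W_{k,J}(z)\geq2^{-d}/\#Z_J\geq6^{-d}2^{-Jd},\qquad z\in Z_J.
\end{equation}

Given $y$ and $J$, choose $\sigma$ with $\sigma_i\partial_if_{J+1}(y)\geq0$ for all $i$. This choice does not depend on $k$. Since $2s_-=|s|-s$,
\[
2\,W_{k,J}*(\sigma_i\partial_if_k)_-(y)=W_{k,J}*|\partial_if_k|(y)-|\partial_if_{J+1}(y)|.
\]
Together with \eqref{e:W}, this gives
\[
2^{-Jd}D_J(y)\leq\frac{6^d}2\sum_{k=0}^J2^{k-J}\sum_{i=1}^d\bigl(W_{k,J}*|\partial_if_k|(y)-|\partial_if_{J+1}(y)|\bigr).
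\]
We sum over $y$ and $J$ and substitute $n=J-k$. The right-hand side becomes
\[
\frac{6^d}2\sum_{n\geq0}2^{-n}\sum_{k\geq0}\bigl(\var(f_k)-\var(f_{k+n+1})\bigr).
\]
The inner sum telescopes and is at most $(n+1)\var(f)$. As $\sum_{n\geq0}2^{-n}(n+1)=4$, the lemma follows.
\end{proof}

Next we return from the smoothed functions to $f$. A vector in $\Gamma_\sigma$ is long in every coordinate, and this leaves room to smooth $f$ at the start of a translation and to undo the smoothing at its end.

\begin{lemma}\label{l:chain}
Let $J\geq1$, $y\in\Z^d$, $\sigma\in\{-1,1\}^d$ and $h\in\Gamma_\sigma$ with $|h|\leq2^{J-1}$. Then
\[
\sum_{x\in y+Z_{J-1}}(f(x)-f(x+h))_+\leq8\sum_{k=0}^J2^kN^\sigma_{k,J}(y).
\]
\end{lemma}

\begin{proof}
Abbreviate $X=y+Z_{J-1}$ and $N_k=N^\sigma_{k,J}(y)$. Write $u\preceq v$ if $\sigma_i(v_i-u_i)\geq0$ for all $i$. For lattice points $0\preceq u\preceq v\preceq h$ and $k\leq J$ we have
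\begin{equation}\label{e:path}
\sum_{x\in X}(f_k(x+u)-f_k(x+v))_+\leq|v-u|N_k.
\end{equation}
Indeed, join $u$ to $v$ by a path with $|v_i-u_i|$ steps equal to $\sigma_ie_i$ for each $i$. Its translates by points of $X$ stay in $y+Z_J$. The increment of $f_k$ along a step $\sigma_ie_i$ is the value of $\sigma_i\partial_if_k$ at the endpoint with the smaller $i$th coordinate. Summing the negative parts over $x$ and over the steps gives \eqref{e:path}.

Let $n=\min_i\sigma_ih_i$ and let $p\geq0$ be the largest integer with $2(2^p-1)\leq n$. Then $p\leq J$ and $|h|\leq2n\leq2^{p+3}$. Put $u_k=(2^k-1)\sigma$ and $v_k=h-u_k$. We have $0\preceq u_p\preceq v_p\preceq h$, so by \eqref{e:path},
\[
\sum_{x\in X}(f_p(x+u_p)-f_p(x+v_p))_+\leq2^{p+3}N_p.
\]
Now let $0\leq k<p$ and $z\in Z_k$. Since $3\cdot2^k-1\leq2(2^p-1)\leq n$,
\[
0\preceq u_k\preceq u_{k+1}+z\preceq h,\qquad0\preceq v_{k+1}+z\preceq v_k\preceq h.
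\]
In both chains, the two middle points are at distance at most $2^{k+1}$. We apply \eqref{e:path} to them and average over $z$. By the convexity of $s\mapsto s_+$,
\begin{align*}
\sum_{x\in X}(f_k(x+u_k)-f_{k+1}(x+u_{k+1}))_+&\leq2^{k+1}N_k,\\
\sum_{x\in X}(f_{k+1}(x+v_{k+1})-f_k(x+v_k))_+&\leq2^{k+1}N_k.
\end{align*}
The $2p+1$ differences that we have estimated add up to $f(x)-f(x+h)$, which proves the lemma.
\end{proof}

To deduce Proposition~\ref{p:mono}, let $j_0$ be the least integer with $2^{j_0-1}\geq L+1$. Given a dyadic cube $P$ of side $2^j$, put $J=j+j_0$. Choose $y\in P\cap\Z^d$ minimising $D_J(y)$, let $\sigma(P)$ attain the minimum in the definition of $D_J(y)$, and set $b(P)=2^{j_0+3}D_J(y)$. Every lattice point within distance $L2^j$ of $P$ lies in $y+Z_{J-1}$, so Lemma~\ref{l:chain} yields \eqref{e:mono}. By the choice of $y$,
\[
b(P)\lesssim\sum_{y'\in P\cap\Z^d}2^{-Jd}D_J(y').
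\]
Hence $\sum_Pb(P)\lesssim\var(f)$ by Lemma~\ref{l:loss}. This proves Proposition~\ref{p:mono}.

\section{Proof of Theorem~\ref{t:general}}\label{s:general}

Since $\var(|f|)\leq\var(f)$, we may assume that $f\geq0$. We fix $L=44\kappa$ and take $\sigma(P)$ and $b(P)$ from Proposition~\ref{p:mono}. For $t>0$ let
\[
E_t=\{f>t\},\qquad U_t=\{M_\F f>t\},
\]
so that $E_t\subseteq U_t$. Section~\ref{s:local} bounds the boundary of $U_t$ at a single scale. Section~\ref{s:types} charges part of this boundary to the boundary of $E_t$, and Section~\ref{s:slide} charges the rest to the numbers $b(P)$.

\subsection{Local perimeter bound}\label{s:local}

An \emph{edge} is a pair $\{x,x+e_i\}\subset\Z^d$. For $E\subseteq\Z^d$, let $\partial E$ be the set of edges with one endpoint in $E$, the \emph{inner} one, and one endpoint outside $E$, the \emph{outer} one. Every $g\colon\Z^d\to[0,\infty)$ satisfies the coarea formula
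\begin{equation}\label{e:coarea}
\var(g)=\int_0^\infty\#\partial\{g>t\}\intd t.
\end{equation}
Let $E^*=E+[-\frac12,\frac12)^d$. The boundary of $E^*$ consists of one unit face for each edge in $\partial E$. The relative isoperimetric inequality for cubes, see \cite[Section~3.4]{AFP00}, therefore has the following consequence. If $E^*$ and its complement both occupy volume at least $v>0$ in $Q(y,\rho)$, then
\begin{equation}\label{e:iso}
v^{(d-1)/d}\lesssim\#\{e\in\partial E\mid|z-y|<\rho+\tfrac12\text{ for both }z\in e\}.
\end{equation}
The \emph{density} of $E$ in $Q(y,\rho)$ is the fraction of the volume of this cube occupied by $E^*$. It is continuous in $(y,\rho)$.

We call an edge in $\partial U$ with inner endpoint $x$ \emph{$\rho$-regular} if there is a $v\in\R^d$ with $|v|\leq\kappa$ such that
\[
Q(x+sv,s)\cap\Z^d\subseteq U\qquad\text{for }0<s\leq\rho.
\]
If $x\in A\subseteq U$ with $A$ as in \eqref{e:average}, then by convexity this holds for every $\rho\leq r$, with $v=(c-x)/r$.

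\begin{lemma}\label{l:regular}
Let $U\subseteq\Z^d$, $y\in\R^d$ and $\rho\geq1$. The number of $\rho$-regular edges in $\partial U$ with inner endpoint in $Q(y,L\rho)$ is $\lesssim\rho^{d-1}$.
\end{lemma}

\begin{proof}
Consider such an edge, with inner endpoint $x$, outer endpoint $x'$ and vector $v$. Choose $w\in\Z^d$ with $|w-v|\leq1/2$. For every integer $2\leq n\leq\rho$,
\[
|(x'+nw)-(x+nv)|\leq1+n/2\leq n,
\]
and hence $x'+nw\in U$. Let $S_w$ be the set of outer endpoints of those edges for which $w$ was chosen. As $S_w$ is disjoint from $U$, the translates $S_w+2nw$ with integers $0\leq n\leq\rho/2$ are pairwise disjoint. There are at least $\rho/2$ of them, and they lie in a cube of side $\lesssim\rho$. Thus $\#S_w\lesssim\rho^{d-1}$. There are boundedly many vectors $w$, and each point belongs to $2d$ edges.
\end{proof}

\subsection{Variation below the maximal function}\label{s:types}

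A cube $Q(y,\rho)$ with $\rho\geq1$ is \emph{$t$-balanced} if $E_t$ has density $1/2$ in it and $Q(y,2\rho)\cap\Z^d\subseteq U_t$. We say that an edge in $\partial U_t$ with inner endpoint $x$ is \emph{good} if
\begin{enumerate}
\item[(a)] $\dist(x,E_t)\leq10\kappa$, or
\item[(b)] for some $\rho\geq1$ the edge is $\rho$-regular and there is a $t$-balanced cube $Q(y,\rho)$ with $|y-x|\leq L\rho$.
\end{enumerate}
The other edges in $\partial U_t$ are \emph{bad}.

\begin{lemma}\label{l:good}
For every $t>0$, the number of good edges in $\partial U_t$ is $\lesssim\#\partial E_t$.
\end{lemma}

\begin{proof}
In case (a), the cube $Q(x,10\kappa)$ contains a point of $E_t$. It also contains the outer endpoint of the edge, which is not in $E_t$. Hence it contains an edge of $\partial E_t$. Each edge of $\partial E_t$ arises in this way for boundedly many $x$.

For each edge satisfying (b), fix $\rho$ and $y$. Assign the edge to the dyadic cube $P\ni x$ whose side $\ell$ satisfies $\ell\leq\rho<2\ell$. By Lemma~\ref{l:regular}, the number of edges assigned to $P$ is $\lesssim\ell^{d-1}$. Suppose that there is at least one. Applying \eqref{e:iso} to its balanced cube, we find $\gtrsim\ell^{d-1}$ edges of $\partial E_t$ whose endpoints $z$ satisfy $|z-y|\leq3\rho/2$. All lattice points of $Q(y,2\rho)$ are in $U_t$, while a neighbour of $x$ is not. Consequently,
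\[
\dist(z,P)\lesssim\ell,\qquad\ell/2\leq\dist(z,\Z^d\setminus U_t)\lesssim\ell.
\]
For a given $z$, only boundedly many dyadic cubes $P$ satisfy these conditions. Summing over $P$ proves the lemma.
\end{proof}

\subsection{Sliding the averages}\label{s:slide}

Consider a bad edge in $\partial U_t$ with inner endpoint $x$. As (a) fails, $x\notin E_t$. Hence there is a pair $(A,\mu)\in\F$ with $x\in A$ and $\mu(f)>t$, and in particular $A\subseteq U_t$. For each level $t$ and each bad edge we fix such a pair, together with $K$, $c$ and $r$ as in \eqref{e:average}. The support of $\mu$ meets $E_t$ and lies in $Q(x,2\kappa r)$, so $r>5$. We assign the edge to the dyadic cube $P$ of side $\ell$ determined by
\[
c\in P,\qquad4\ell\leq r<8\ell.
\]
Note that $|x-c|\leq8\kappa\ell$ and that the edge is $\rho$-regular for all $\rho\leq\ell$.

\begin{lemma}\label{l:low}
In this situation, $E_t$ has density less than $1/2$ in $Q(c,\ell)$.
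\end{lemma}

\begin{proof}
For $1\leq\rho\leq\ell$ let $y_\rho=x+\frac\rho\ell(c-x)$. Then $|y_\rho-x|\leq8\kappa\rho$, and by convexity $Q(y_\rho,2\rho)\subseteq Q(y_\rho,\rho r/\ell)\subseteq K$. Since (b) fails, the density of $E_t$ in $Q(y_\rho,\rho)$ never equals $1/2$. Since (a) fails, it vanishes for $\rho=1$. By continuity it is less than $1/2$ for $\rho=\ell$.
\end{proof}

Let $T(P)$ be the set of all $t>0$ such that some bad edge in $\partial U_t$ is assigned to $P$. The following lemma is the only place where translation invariance is used.

\begin{lemma}\label{l:slide}
The diameter of $T(P)$ is at most $\epsilon(P)=\kappa(3L)^d\ell(P)^{1-d}b(P)$.
\end{lemma}

\begin{proof}
We omit the argument $P$ from $\ell$, $\sigma$, $b$ and $\epsilon$. Suppose that $t,t'\in T(P)$ and $t'>t+\epsilon$. Let $x$ and $c$ belong to a bad edge at level $t$ assigned to $P$. Let $(A',\mu')$, $K'$ and $c'$ belong to one at level $t'$. Then $|c-c'|\leq\ell$ and
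\[
\mu'(f)>t+\epsilon,\qquad Q(c',4\ell)\subseteq K',\qquad\supp\mu'\subseteq Q(c',8\kappa\ell),\qquad\mu'\leq\kappa\ell^{-d}.
\]
Put $N=33\kappa\ell$. We will show that one of the cubes $Q(c+s\sigma,\ell)$ with real $0\leq s\leq N$ is $t$-balanced.

First let $0\leq n\leq N$ be an integer. By \eqref{e:mono} with $h=n\sigma$,
\[
\sum_z\mu'(z)f(z+n\sigma)\geq\mu'(f)-\kappa\ell^{1-d}b>t.
\]
Since $\F$ is translation invariant, it follows that $A'+n\sigma\subseteq U_t$. For $n=\lfloor s\rfloor$ we have $Q(c+s\sigma,2\ell)\subseteq Q(c'+n\sigma,4\ell)\subseteq K'+n\sigma$. Therefore
\begin{equation}\label{e:tube}
Q(c+s\sigma,2\ell)\cap\Z^d\subseteq U_t\qquad\text{for }0\leq s\leq N.
\end{equation}

Next let $Y=Q(c+N\sigma,2\ell)\cap\Z^d$. If $y\in Y$ and $z\in\supp\mu'$, then $h=y-z$ satisfies $|h-N\sigma|\leq(8\kappa+3)\ell\leq N/3$. Thus $\sigma_ih_i\geq2N/3$ for all $i$ and $|h|\leq4N/3=L\ell$. In particular $h\in\Gamma_\sigma$. There are at most $(3L\ell)^d$ such vectors $h$, so \eqref{e:mono} gives
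\[
\sum_{y\in Y}(\mu'(f)-f(y))_+
\leq\sum_{y\in Y}\sum_z\mu'(z)(f(z)-f(y))_+
\leq\kappa\ell^{-d}(3L\ell)^d\ell b=\epsilon\ell^d.
\]
Each $y\in Y\setminus E_t$ contributes more than $\epsilon$ to the left-hand side. Hence $\#(Y\setminus E_t)<\ell^d$. The cube $Q(c+N\sigma,\ell)$ has volume $(2\ell)^d$ and is contained in $Y^*$, so $E_t$ has density greater than $1/2$ in it.

By Lemma~\ref{l:low} and continuity, $E_t$ has density $1/2$ in $Q(c+s\sigma,\ell)$ for some $s\in[0,N]$. This cube is $t$-balanced by \eqref{e:tube}, and $|c+s\sigma-x|\leq41\kappa\ell\leq L\ell$. Thus the edge at level $t$ satisfies (b) with $\rho=\ell$, although it is bad. This contradiction proves the lemma.
\end{proof}

\subsection{Global variation bound}

By Lemma~\ref{l:slide}, each $T(P)$ lies in a closed interval $I(P)$ of length $\epsilon(P)$. The bad edges assigned to $P$ at a given level are $\ell(P)$-regular, and their inner endpoints are within distance $8\kappa\ell(P)$ of $P$. Hence Lemmas~\ref{l:regular} and~\ref{l:good} show that for every $t>0$,
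\[
\#\partial U_t\lesssim\#\partial E_t+\sum_P\ell(P)^{d-1}\mathbf 1_{I(P)}(t).
\]
We integrate over $t$ and use \eqref{e:coarea} and Proposition~\ref{p:mono} to obtain
\[
\var(M_\F f)\lesssim\var(f)+\sum_Pb(P)\lesssim\var(f).
\]
This proves Theorem~\ref{t:general}, and with it Theorem~\ref{t:main}.

\section{Fractional setting}\label{s:frac}

The case $\beta=0$ of Theorem~\ref{t:frac} is Theorem~\ref{t:main}. From now on let $\beta>0$. We may assume that $f\in\ell^1(\Z^d)$ is nonnegative and not identically zero. Let $m$ denote either $\Mu_\beta f$ or $M_\beta f$. We reduce $\|\nabla m\|_q$ to a sum over dyadic cubes, estimate this sum when $\alpha<1$, and finally show that \eqref{e:frac} fails when $\alpha=1$.

\subsection{Gradient bound}

Fix $\gamma$ with $Q(0,1)\subseteq\gamma\Omega$. The set $(\Omega_{c,r})^*$ is contained in $c+(r+\gamma)\Omega$, and for $r\geq\gamma$ it contains $c+(r-\gamma)\Omega$. Hence, uniformly in $c$,
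\begin{equation}\label{e:count}
\#\Omega_{c,r}=\operatorname{vol}(\Omega)r^d+O((1+r)^{d-1}),
\end{equation}
and $\#\Omega_{c,r}\approx(1+r)^d$ whenever this set is nonempty. Testing with $\Omega_{x,\gamma s}$ shows that
\begin{equation}\label{e:lower}
m(x)\gtrsim s^{\beta-d}\sum_{|y-x|\leq s}f(y),\qquad s\geq1.
\end{equation}
Since $f$ is summable and $\beta<d$, the supremum defining $m(x)$ is attained. Fix a maximising set $A_x=\Omega_{c_x,r_x}$ for every $x$, with $c_x=x$ in the centred case. The next lemma is the enlargement argument of \cite{BW21}, whose fractional version on $\R^d$ goes back to Kinnunen and Saksman \cite{KS03}.

\begin{lemma}\label{l:grad}
If $\{x,x'\}$ is an edge, then $m(x)-m(x')\lesssim m(x)/(1+r_x)$.
\end{lemma}

\begin{proof}
The set $A'=\Omega_{c_x+x'-x,\,r_x+\gamma}$ contains $A_x$ and occurs in the supremum defining $m(x')$. Therefore
\[
m(x')\geq\Bigl(\frac{\#A_x}{\#A'}\Bigr)^{1-\beta/d}m(x)\geq\frac{\#A_x}{\#A'}\,m(x).
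\]
By \eqref{e:count}, $1-\#A_x/\#A'\lesssim1/(1+r_x)$.
\end{proof}

Assign each $x$ to the dyadic cube $P\ni x$ with $\ell(P)\leq1+r_x<2\ell(P)$, and let $\mathcal P$ be the set of cubes that occur. Among the points assigned to $P\in\mathcal P$, let $x_P$ maximise $m$. Let $\lambda_P>0$ be the mean of $f$ on $A_{x_P}$, so that $m(x_P)\approx\ell(P)^\beta\lambda_P$. We apply Lemma~\ref{l:grad} to each edge at the endpoint where $m$ is larger. As $q\geq1$ and $d/q=d-\beta+\alpha$, this gives
\begin{equation}\label{e:reduce}
\|\nabla m\|_q\lesssim\Bigl\|\sum_{P\in\mathcal P}\ell(P)^{\beta-1}\lambda_P\mathbf 1_P\Bigr\|_{\ell^q}\leq\sum_{P\in\mathcal P}\ell(P)^{d-1+\alpha}\lambda_P.
\end{equation}

\subsection{Global bound}

Together with \eqref{e:reduce}, the following lemma proves \eqref{e:frac} for $\alpha<1$. Its proof uses an observation from \cite{Wei22b}: nearby maximising sets of very different sizes have very different means.

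\begin{lemma}
If $0\leq\alpha<1$, then
\[
\sum_{P\in\mathcal P}\ell(P)^{d-1+\alpha}\lambda_P\lesssim\var(f)^{1-\alpha}\|f\|_{\ell^1}^\alpha.
\]
\end{lemma}

\begin{proof}
For an integer $\Lambda\geq1$ let $R_P=Q(x_P,\Lambda\ell(P))\cap\Z^d$. By \eqref{e:lower}, the mean of $f$ on $R_P$ is $\lesssim\Lambda^{-\beta}\lambda_P$, with a constant independent of $\Lambda$. We fix $\Lambda=\Lambda(d,\Omega,\beta)$ so large that this mean is at most $\lambda_P/4$ and that $A_{x_P}\subseteq R_P$.

As before, let $E_t=\{f>t\}$. Let $v_P(t)=\#(E_t\cap R_P)$ and let $p_P(t)$ be the number of edges in $\partial E_t$ that are contained in $R_P$. For $t\geq\lambda_P/2$, Chebyshev's inequality gives
\[
v_P(t)\leq\frac{\lambda_P}{4t}\#R_P\leq\frac12\#R_P.
\]
Hence \eqref{e:iso}, applied in $Q(x_P,\Lambda\ell(P)+\frac12)$, shows that for these $t$,
\[
v_P(t)\lesssim v_P(t)^{1/d}p_P(t)\lesssim\ell(P)(\lambda_P/t)^{1/d}p_P(t).
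\]
On the other hand,
\[
\ell(P)^d\lambda_P\lesssim\sum_{y\in A_{x_P}}(f(y)-\lambda_P/2)\leq\int_{\lambda_P/2}^\infty v_P(t)\intd t.
\]
Put $\eta=(1-\alpha)/d>0$. Let $w_P(t)=(\lambda_P/t)^\eta$ for $t\geq\lambda_P/2$ and $w_P(t)=0$ otherwise. Writing $v_P=v_P^\alpha v_P^{1-\alpha}$, we conclude from the last two estimates that
\begin{equation}\label{e:single}
\ell(P)^{d-1+\alpha}\lambda_P\lesssim\int_0^\infty w_P(t)v_P(t)^\alpha p_P(t)^{1-\alpha}\intd t.
\end{equation}

We claim that for all $z\in\Z^d$ and $t>0$,
\begin{equation}\label{e:overlap}
\sum_{P\in\mathcal P;\,z\in R_P}w_P(t)\lesssim1.
\end{equation}
Among the cubes that contribute a nonzero term, let $P_0$ have the smallest side. For any contributing cube $P$, the set $A_{x_P}$ lies within distance $3\Lambda\ell(P)$ of $x_{P_0}$. By \eqref{e:lower},
\[
\ell(P)^\beta\lambda_P\lesssim m(x_{P_0})\lesssim\ell(P_0)^\beta\lambda_{P_0}\leq2\ell(P_0)^\beta t.
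\]
Thus $w_P(t)\lesssim(\ell(P_0)/\ell(P))^{\beta\eta}$. Boundedly many cubes of each side contribute and $\beta\eta>0$, so \eqref{e:overlap} follows.

By \eqref{e:overlap} and \eqref{e:coarea},
\begin{align*}
\sum_P\int_0^\infty w_Pv_P\intd t&\lesssim\int_0^\infty\#E_t\intd t=\|f\|_{\ell^1},\\
\sum_P\int_0^\infty w_Pp_P\intd t&\lesssim\int_0^\infty\#\partial E_t\intd t=\var(f).
\end{align*}
The lemma now follows by summing \eqref{e:single} over $P$ and applying H\"older's inequality.
\end{proof}

\subsection{Failure for $\alpha=1$}

If $\alpha=1$, then $1\leq\beta<d$, and $q=d/(d-\beta+1)$ satisfies $1\leq q<d$. Let $f$ be the indicator function of the origin. Then $m$ tends to zero at infinity, and $m(x)\gtrsim(1+|x|)^{\beta-d}$ by \eqref{e:lower}. The Sobolev inequality on $\Z^d$ states that $\|g\|_{\ell^{dq/(d-q)}}\lesssim\|\nabla g\|_q$ for every $g$ that tends to zero at infinity. Here $dq/(d-q)=d/(d-\beta)$, and
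\[
\sum_{x\in\Z^d}m(x)^{d/(d-\beta)}\gtrsim\sum_{x\in\Z^d}(1+|x|)^{-d}=\infty.
\]
Hence $\|\nabla m\|_q=\infty$ and \eqref{e:frac} fails. This finishes the proof of Theorem~\ref{t:frac}.

\end{document}
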